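\documentclass[a4paper,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\swapnumbers
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{assumption}[thm]{Assumption}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\ka}{\kappa}
\newcommand{\spd}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Minkowski type problems in every genus]{Weingarten surfaces and Minkowski type problems of every genus in the sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35J60, 53A10, 53C42, 58J05}
\keywords{Minkowski problem, Weingarten surfaces, Lawson surfaces, degree theory}

\begin{abstract}
We prove that every uniformly elliptic Weingarten equation $F(\ka_1,\ka_2)=0$ with $F(0,0)=0$ has closed embedded solutions of every genus in $S^3$. The function $F$ may also depend on the position and the normal, if it is invariant under a product of two dihedral groups.
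\end{abstract}

\maketitle
\tableofcontents

\setcounter{section}{-1}
\section{Introduction}

A Minkowski type problem asks for a closed hypersurface whose principal curvatures satisfy a given relation depending on the normal. For the Gau{\ss} curvature in Euclidean space see Cheng and Yau \cite{CY}, and for the other elementary symmetric polynomials Guan and Guan \cite{GG}. Gerhardt \cite{Ge} posed the problem in $S^{n+1}$ and solved it for a large class of curvature functions, assuming either barriers or invariance under a group of isometries. Guang, Li and Wang \cite{GLW} removed these assumptions for the Gau{\ss} curvature, and Rosenberg and Smith \cite{RS} developed a degree theory in Riemannian manifolds. The fully nonlinear equations in these papers are solved by convex spheres.

The question we address is whether such equations have closed solutions of higher topological type. Consider in $S^3$ an elliptic Weingarten equation
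\begin{equation}\label{E:W}
F(\ka_1,\ka_2)=0 .
\end{equation}
Solutions of genus $0$ are round, see \cite{Ho,GM}. Brendle \cite{Br} proved, under structure conditions on $F$, that embedded solutions of genus $1$ are rotational. For the mean curvature $F=H$, Lawson \cite{La} constructed embedded solutions $\xi_{a,b}$ of genus $ab$ for all $a,b\ge 1$, and further examples are due to Karcher, Pinkall and Sterling \cite{KPS} and many others. To our knowledge, the closed embedded solutions of higher genus known so far are surfaces of constant mean curvature, their parallel surfaces, and small perturbations of these.

Equation \eqref{E:W} is said to be of \emph{minimal type} if great spheres solve it, cf.\ \cite{ST}. Lawson's method does not apply to these equations. There is in general no functional to minimize. Moreover, reflection in a great circle on the surface reverses the normal, and the only symmetric elliptic relation preserved by this operation is $H=0$. Nevertheless his theorem holds for the whole uniformly elliptic class.

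\begin{thm}\label{T:A}
Let $F\in C^\infty(\R^2)$ be symmetric with $F(0,0)=0$ and $\Lambda^{-1}\le \partial F/\partial\ka_i\le\Lambda$ for some $\Lambda\ge1$. Then \eqref{E:W} has a smooth, closed, embedded solution $M\subset S^3$ of every genus $g$. For $g\ge1$ there are at least as many noncongruent solutions as factorizations $g=ab$ with $1\le a\le b$.
\end{thm}

No concavity or homogeneity is required, and $\Lambda$ is arbitrary. Theorem~\ref{T:A} follows from a result for equations involving the position $x$ and the normal $\nu$, both regarded as points of $S^3\subset\C^2$. For integers $m,k\ge2$ let
\[
G=D_m\times D_k
\]
be the product of the dihedral groups of orders $2m$ and $2k$, acting on the two factors of $\C^2$.

\begin{assumption}\label{A}
The function $F=F(\ka,y)$, where $\ka\in\R^2$ and $y=(x,\nu)\in S^3\times S^3$, is locally Lipschitz and symmetric in $\ka$. It satisfies
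\[
F(0,y)=0,\qquad F(\ka,\gamma x,\gamma\nu)=F(\ka,x,\nu)\quad\forall\,\gamma\in G,
\]
and, almost everywhere,
\[
\Lambda^{-1}\le \frac{\partial F}{\partial\ka_i}\le\Lambda,\qquad |D_yF|\le\Lambda(1+|\ka|).
\]
\end{assumption}

\begin{thm}\label{T:B}
Under Assumption~\ref{A} there is a closed, embedded, $G$-invariant surface $M\subset S^3$ of genus $(m-1)(k-1)$ and of class $C^{2,\alpha}$, for some $\alpha>0$, such that
\begin{equation}\label{E:F}
F(\ka,x,\nu)=0\qquad\text{on }M.
\end{equation}
If $F$ is smooth, so is $M$.
\end{thm}

The choice $F=\min\ka_i+f(\nu)\max\ka_i$ solves a Minkowski type problem for saddle surfaces.

\begin{cor}
Let $0<f\in C^{0,1}(S^3)$ be invariant under $G$. Then there is a closed embedded surface of genus $(m-1)(k-1)$ and class $C^{2,\alpha}$ whose principal curvatures $\ka_1\le0\le\ka_2$ satisfy
\[
\ka_1=-f(\nu)\,\ka_2 .
\]
In particular, every negative constant occurs in every genus as the ratio of the principal curvatures at the non-flat points.
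\end{cor}

Uniform ellipticity cannot simply be dropped from our construction, see Remark~\ref{R:sharp}. We make no claim about equations with $F(0,y)\ne0$.

As in \cite{Ge}, we deform the equation to one whose invariant solution is unique and nondegenerate, and count solutions modulo $2$. Convexity is replaced by a property of the Gau{\ss} map: it sends the part of $M$ in a chamber of $G$ into a fixed simplex. This gives an area bound without a variational structure, and it confines a possible blow-up of the curvature to the vertices of the chambers. Blow-up at a vertex would force the surfaces to collapse to a doubled great sphere, which a barrier argument excludes.

Section~\ref{S:1} fixes the class of surfaces. The Gau{\ss} map is studied in Section~\ref{S:2}, and the a priori estimates are derived in Sections~\ref{S:3} and~\ref{S:4}. Section~\ref{S:5} treats the equation $H=0$. The existence proof for smooth $F$ is given in Section~\ref{S:6}, and the general case follows in Section~\ref{S:7}.

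\section{Notations and definitions}\label{S:1}

Points of $\C^2=\R^4$ are written $x=(z,w)$. The principal curvatures of a surface are the eigenvalues of $A=d\nu$, and $H=\ka_1+\ka_2$. The great spheres fixed by reflections in $G$ are called \emph{mirrors}. A fundamental domain of $G$ is the tetrahedron
\[
T=\{\,(z,w)\in S^3: 0\le\arg z\le\tfrac\pi m,\ 0\le\arg w\le\tfrac\pi k\,\}
\]
with vertices
\[
v_1=(e^{i\pi/m},0),\quad v_2=(1,0),\quad v_3=(0,1),\quad v_4=(0,e^{i\pi/k}).
\]
Let $V$ be the finite set of their images under $G$. Let $T_i$ be the face opposite to $v_i$ and $n_i$ its interior unit normal. We put
\[
x_i=\spd x{n_i},\qquad \nu_i=\spd\nu{n_i},
\]
with indices modulo $4$. Note that $\spd{n_i}{n_j}\le0$ for $i\ne j$ and that $\spd{n_i}{v_j}\ge0$ for all $i,j$.

\begin{definition}
A closed, embedded, $G$-invariant $C^2$-surface $M\subset S^3\setminus V$ is \emph{admissible} if it meets the mirrors orthogonally and $Q=M\cap T$ is a disc bounded by four arcs $s_i=Q\cap T_i$ in the cyclic order $s_1,s_2,s_3,s_4$.
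\end{definition}

The disc $Q$ separates $v_1,v_3$ from $v_2,v_4$, and $s_i$ cuts the vertex $v_{i+2}$ off the face $T_i$. We always let $\nu$ point to the side containing $v_1,v_3$; it is $G$-equivariant. The corner $s_1\cap s_2$ lies on the circle $\{z=0\}$ and has $2k$ images under $G$. The corner $s_3\cap s_4$ lies on $\{w=0\}$ and has $2m$ images. The surface $M$ is connected, and counting the cells of its tiling by $4mk$ copies of $Q$ gives
\begin{equation}\label{E:chi}
\chi(M)=2m+2k-2mk .
\end{equation}
Thus its genus is $(m-1)(k-1)$.

The involution
\[
\sigma(z,w)=(e^{i\pi/m}\bar z,e^{i\pi/k}\bar w)
\]
normalizes $G$, preserves $T$, and exchanges $v_1$ with $v_2$ and $v_3$ with $v_4$. It therefore maps admissible surfaces to admissible surfaces and reverses our choice of normal.

On a solution of \eqref{E:F} the mean value theorem gives $a_1\ka_1+a_2\ka_2=0$ with $\Lambda^{-1}\le a_i\le\Lambda$. Hence
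\begin{equation}\label{E:qc}
|A|^2\le-2\Lambda^2\ka_1\ka_2 .
\end{equation}

We shall use \emph{projective charts}, i.e., central projections of open hemispheres onto $\R^3$. If a surface is the graph of $u=u(\xi)$ in such a chart, its second fundamental form is a nonzero multiple of $D^2u$. So \eqref{E:qc} implies a linear equation
\begin{equation}\label{E:lin}
a^{ij}u_{ij}=0,
\end{equation}
whose ellipticity constants depend only on $\Lambda$ and on bounds for $\xi$, $u$ and $Du$. The strong maximum principle and the Harnack inequality hold for \eqref{E:lin}, see \cite{GT}.

Suppose now that $F$ is smooth and that $M$ is a smooth admissible solution. Then the $a^{ij}$ can be chosen smooth: regard $F$ as a function of $A$ and integrate its derivative along $tA$, $0\le t\le1$. Center the chart at $p\in M$ and write $M$ as a graph over its tangent plane. Since $M$ is not a great sphere, the theorem of Hartman and Wintner \cite{HW} yields
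\begin{equation}\label{E:HW}
u=P+O(|\xi|^{d+1}),
\end{equation}
where $P\neq0$ is a homogeneous polynomial of degree $d=d(p)\ge2$ with $a^{ij}(0)P_{ij}=0$. The expansion may be differentiated. Consequently the umbilics are the points with $d\ge3$. They are isolated, and the principal line fields have index $1-d/2$ there. At all other points $\ka_1\ka_2<0$.

\begin{lem}\label{L:max}
Let $F$ and $M$ be smooth as above, and let $a,b\in\R^4$ be linearly independent. Then neither $\spd xa/\spd xb$ nor $\spd\nu a/\spd\nu b$ has a local extremum on $M$ at a point where the denominator is nonzero.
\end{lem}

\begin{proof}
It suffices to show that, for $c\neq0$, the functions $\spd xc$ and $\spd\nu c$ change sign near each of their zeros $p$. For $\spd xc$ this follows from \eqref{E:HW}. In the chart, $x$ and $\nu$ are proportional to $(1,\xi,u)$ and $(\xi\cdot Du-u,-Du,1)$. If $\spd{\nu(p)}c=0$, then $c=(c_0,c',0)$. The leading term of $\spd\nu c$ is then a nonzero multiple of $c'\cdot DP$ if $c'\ne0$, and of $P$ otherwise. After a linear change of variables both are nonzero harmonic polynomials of positive degree, so they change sign.
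\end{proof}

In Sections~\ref{S:2}--\ref{S:4} a \emph{solution} is a smooth admissible solution of \eqref{E:F} for some smooth $F$ satisfying Assumption~\ref{A}. The constants $c,C>0$ depend only on $m$, $k$ and $\Lambda$.

\section{The Gau{\ss} map}\label{S:2}

Write $\nu=(\nu',\nu'')\in\C\times\C$.

\begin{lem}\label{L:index}
On a solution $M$ we have $d=m$ where $z=0$, $d=k$ where $w=0$, and $d=2$ elsewhere. Moreover, $\nu'$ vanishes only where $z=0$, and $\nu''$ only where $w=0$.
\end{lem}

\begin{proof}
At a point with $z=0$ the tangent plane is $\C\times\{0\}$, and $u$ is invariant under rotation by $2\pi/m$. If $m\ge3$, then $a^{ij}(0)$ is a multiple of $\delta^{ij}$ by invariance. So $P$ is harmonic, and $m$ divides $d$. In any case $d\ge m$. Likewise $d\ge k$ where $w=0$.

These points contribute at most
\[
2k(1-\tfrac m2)+2m(1-\tfrac k2)=\chi(M)
\]
to the index sum of a principal line field, and any further umbilic has negative index. The first assertion now follows from the Poincar\'e--Hopf theorem.

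Next consider the form $d\arg w$ on $M$. It has singularities of index $1$ at the $2m$ points where $w=0$. Its zeros are the points at which $M$ is tangent to a level set of $\arg w$, that is, the points with $\nu'=0$. By \eqref{E:HW} a zero has index $1-d<0$. The points with $z=0$ or $w=0$ already contribute $2m+2k(1-m)=\chi(M)$, so there are no other zeros. The argument for $\nu''$ is the same.
\end{proof}

\begin{thm}\label{T:cone}
On a solution, $\nu(Q)$ is contained in the pointed cone
\[
\mathcal C=\{\,\nu\in\R^4: \nu_1\ge0,\ \nu_2\le0,\ \nu_3\ge0,\ \nu_4\le0\,\}.
\]
\end{thm}

\begin{proof}
(i) We begin with $\partial Q$. The arc $s_i$ is a line of curvature, and its geodesic curvature in the mirror is, up to sign, a principal curvature of $M$. By Lemma~\ref{L:index} it does not vanish in the interior of $s_i$.

The face $T_i$ has a right angle at $v=v_{i+2}$, and $s_i$ meets the two adjacent edges orthogonally. Reflecting $s_i$ in these edges, within the mirror, we obtain a simple closed curve around $v$ whose curvature has one sign. In the projective chart centered at $v$ it is therefore a convex oval, symmetric in both axes. Hence its exterior normal along $s_i$ is
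\[
-a v+be+b'e',\qquad a,b,b'\ge0,
\]
where $e,e'$ are the unit tangent vectors of the two edges at $v$. The vector $\nu$ is the exterior normal for even $i$ and the interior normal for odd $i$. This gives
\begin{align*}
\nu&=av_3-bn_4-b'v_2&&\text{on }s_1, &\nu&=-av_4+bn_3+b'v_1&&\text{on }s_2,\\
\nu&=av_1-bn_2-b'v_4&&\text{on }s_3, &\nu&=-av_2+bn_1+b'v_3&&\text{on }s_4 .
\end{align*}
All the vectors $(-1)^{j+1}v_j$ and $(-1)^{j+1}n_j$ lie in $\mathcal C$. Thus $\nu(\partial Q)\subset\mathcal C$.

(ii) Let $p=s_1\cap s_2$. The inequalities $\nu_1\ge0\ge\nu_2$ say that $\nu'$ lies in a sector $\mathcal C'\subset\C$ of angle $\pi-\pi/m$. By Lemma~\ref{L:index} there is a continuous branch $\theta$ of $\arg\nu'$ on the simply connected set $Q\setminus\{p\}$. By (i), its values on the connected set $\partial Q\setminus\{p\}$ lie in one interval $I$ corresponding to $\mathcal C'$.

Near $p$ we have $\nu'=-DP+O(|\xi|^m)$. Here $P$ is a nonzero multiple of $\operatorname{Re}\xi^m$ if $m\geq3$, and an indefinite diagonal quadratic form if $m=2$. In either case $\arg DP$ turns monotonically through the angle $\pi-\pi/m$ as $\xi$ moves from $s_1$ to $s_2$. So all limit values of $\theta$ at $p$ belong to $I$ as well.

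By Lemma~\ref{L:max}, $\theta$ has no interior extremum. Hence $\theta\in I$ everywhere, that is, $\nu_1\ge0\ge\nu_2$ on $Q$. Applying the argument to $\nu''$ gives $\nu_3\ge0\ge\nu_4$.
\end{proof}

\begin{cor}\label{C:area}
A solution satisfies, for every ball $B_r\subset S^3$,
\[
|M\cap B_r|\le Cr^2,\qquad \int_M|A|^2\le C .
\]
\end{cor}

\begin{proof}
For $n=n_1-n_2+n_3-n_4$ we have $\spd\nu n=\sum|\nu_i|\ge c$ on $Q$. Apply the divergence theorem to the vector field $n-\spd nx x$ on the part of $T\cap B_r$ lying on one side of $Q$. The rest of its boundary has area at most $Cr^2$, so $|Q\cap B_r|\le Cr^2$. Summing over $G$ gives the first estimate. The second follows from \eqref{E:qc} and the Gau{\ss}--Bonnet formula $-\int_M\ka_1\ka_2=|M|-2\pi\chi(M)$.
\end{proof}

\begin{rem}\label{R:sharp}
For $\beta>0$ the equation $\ka_1+\ka_2+\beta\ka_1\ka_2=0$, $\ka_i>-1/\beta$, is elliptic and of minimal type, but not uniformly elliptic. Part (i) of the proof above applies to any of its smooth admissible solutions. The oval generated by $s_3$ has geodesic curvature less than $1/\beta$, so it encloses a disc of radius $\arctan\beta$ by Blaschke's rolling theorem. It also lies in a lune of inradius $\pi/m$. Thus no admissible solution exists if $\arctan\beta>\pi/m$.
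\end{rem}

\section{Curvature estimates}\label{S:3}

We use Nirenberg's estimate for equations in two variables, see \cite{Ni} or \cite[Section~17.3]{GT}. Let $u$ be a smooth solution of $\mathcal F(D^2u,Du,u,\xi)=0$ in a disc. If $|u|_{C^2}$ is bounded, and if along $u$ the operator $\mathcal F$ is uniformly elliptic with bounded first derivatives, then $u$ satisfies an interior $C^{2,\alpha}$-estimate depending only on these bounds. No concavity is needed.

Magnification by $\lambda\ge1$ replaces $F$ by $\lambda^{-1}F(\lambda\ka,y)$, which obeys the same bounds. Hence a bound for $|A|$ at any small scale gives $C^{2,\alpha}$-bounds for the local graphs at that scale.

\begin{thm}\label{T:curv}
A solution satisfies $|A|\dist(\cdot,V)\le C$.
\end{thm}

\begin{proof}
Suppose that $M_j$ are solutions and that the maxima of $|A|\dist(\cdot,V)$, attained at $p_j\in Q_j$, tend to infinity. Put $\lambda_j=|A|(p_j)$. After passing to a subsequence, $p_j\to p$, and the surfaces magnified by $\lambda_j$ about $p_j$ converge in $C^2_{\mathrm{loc}}$ to a complete connected immersed surface $\Sigma$ in the Euclidean space $p^\perp$. It satisfies \eqref{E:qc}, its intrinsic balls of radius $r$ have area at most $Cr^2$, and $|A|=1$ at the base point.

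We claim that the Gau{\ss} map of $\Sigma$ omits an open set. We may assume that each sequence $\lambda_jx_i(p_j)$ is bounded or tends to infinity. Let $I$ be the set of indices for which it is bounded. Since $\lambda_j\dist(p_j,V)\to\infty$, it has at most two elements. Let $G_I$ be the group generated by the reflections in the faces $T_i$, $i\in I$. For fixed $R$ and large $j$, the ball of radius $R/\lambda_j$ about $p_j$ lies in $G_IT$. By Theorem~\ref{T:cone} the normals of $\Sigma$ therefore belong to the closed set $G_I\mathcal C$.

Choose a unit vector $e$ orthogonal to $p$ and to all $n_i$, $i\in I$. It is fixed by $G_I$. As $\mathcal C$ is pointed, one of the vectors $\pm e$ does not lie in $\mathcal C$, hence not in $G_I\mathcal C$. This proves the claim.

We conclude with an argument from Simon's theory of quasiconformal Gau{\ss} maps \cite{Si}; see also \cite{FGM}. On the complement of a cap, the area form of $S^2$ equals $d\omega$ for a bounded form $\omega$. By \eqref{E:qc} and Stokes' theorem, every Lipschitz function $\eta$ with compact support on $\Sigma$ satisfies
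\[
\int_\Sigma\eta^2|A|^2\le2\Lambda^2\Big|\int_\Sigma\eta^2\nu^*d\omega\Big|\le C'\int_\Sigma|\eta|\,|D\eta|\,|A|,
\]
with $C'$ independent of $\eta$. Thus $\int\eta^2|A|^2\le C'^2\int|D\eta|^2$. Because of the quadratic area growth, logarithmic cut-off functions make the right-hand side tend to zero. Hence $A\equiv0$, a contradiction.
\end{proof}

\section{Lower order bounds}\label{S:4}

It remains to keep the solutions away from $V$. We need a barrier which grows faster than linearly at a point.

\begin{lem}\label{L:bar}
There is $0<\mu<1$, depending only on the ellipticity constants, with the following property. Let $u\ge0$ solve \eqref{E:lin} on the annulus $\rho_1\le|\xi|\le\rho_2$, or on a finite covering of it. Then
\[
u\ge\frac{|\xi|^\mu-\rho_1^\mu}{\rho_2^\mu}\,\min_{|\xi|=\rho_2}u .
\]
\end{lem}

\begin{proof}
The Hessian of $|\xi|^\mu$ has the eigenvalues $\mu|\xi|^{\mu-2}$ and $\mu(\mu-1)|\xi|^{\mu-2}$. So $|\xi|^\mu$ is a subsolution if $\mu$ is close to $1$, and the maximum principle applies.
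\end{proof}

\begin{lem}\label{L:mirror}
Let a connected immersed surface $\Sigma$ be a $C^2_{\mathrm{loc}}$-limit of pieces of solutions. If $\Sigma$ is tangent to a mirror $S$ at some point, then $\Sigma\subset S$.
\end{lem}

\begin{proof}
Solutions meet $S$ orthogonally. Near a point of tangency the approximating pieces are almost parallel to $S$, and therefore disjoint from it. Thus $\Sigma$ lies locally on one side of $S$, and by the strong maximum principle it lies locally in $S$. The set of points of tangency is hence open and closed.
\end{proof}

\begin{thm}\label{T:dist}
A solution satisfies $\dist(M,V)\ge c$.
\end{thm}

\begin{proof}
Suppose that $M_j$ are solutions with $\dist(Q_j,v)\to0$ for a vertex $v$ of $T$. By Corollary~\ref{C:area} and Theorem~\ref{T:curv}, a subsequence converges in $C^2_{\mathrm{loc}}$, sheet by sheet, to a properly immersed surface $M_\infty$ in $S^3\setminus V$. Its image is $G$-invariant, $\int|A|^2$ is finite, and no two of its sheets intersect transversally.

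(i) \emph{Some component of $M_\infty$ lies in a mirror.}
Let $r=\dist(\cdot,v)$. The finiteness of $\int|A|^2$ and the scale invariant $C^{2,\alpha}$-bounds imply that $r|A|\to0$ on $M_\infty$ as $r\to0$. In particular, $r^2$ is strictly convex on $M_\infty\cap\{r<\rho\}$ for small $\rho$.

Each $Q_j$ is connected and meets the face opposite to $v$. Hence $M_\infty\cap\{r<\rho\}$ has a component $E$ with $v\in\bar E$. The proper function $r:E\to(0,\rho)$ has no critical points. Indeed, all of them would be nondegenerate minima, and by Morse theory $E$ would then be a disc at positive distance from $v$.

Let $q_l\in E$ tend to $v$, and magnify by $1/r(q_l)$ about $v$. A subsequence of the sheets through $q_l$ converges, away from the origin, to a plane $\Pi$. This plane contains the origin, for otherwise $r$ would have local minima on $E$. Furthermore, $\Pi$ is invariant under the stabilizer of $v$, for otherwise two sheets of $M_\infty$ would intersect transversally.

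The stabilizer acts on $T_vS^3=\C\times\R$ as $D_m\times\mathbb Z_2$ or $D_k\times\mathbb Z_2$. It has at most three invariant planes, and each is tangent to a mirror. Since the sets $E\cap\{r<\rho'\}$ are connected, $\Pi$ does not depend on the sequence. So $\Pi=T_vS$ for a fixed mirror $S$.

In the projective chart centered at $v$, the end of $E$ is therefore the graph of a function $u$ on a finite covering of a punctured disc in $S$, with
\[
u=o(|\xi|),\qquad Du=o(1).
\]
The approximating sheets do not meet $S$, so we may assume $u\ge0$. Letting $\rho_1\to0$ in Lemma~\ref{L:bar}, we see that $u$ must vanish somewhere on every small circle. By Lemma~\ref{L:mirror} the component of $M_\infty$ containing $E$ lies in $S$. Being properly immersed, it covers $S\setminus V$.

(ii) \emph{The surfaces contain graphs over $S$.}
If $S$ belongs to a factor $D_l$ of $G$ with $l\ge3$, then a rotated copy of $S$ intersects $S$ transversally. This is impossible. Exchanging the factors of $\C^2$ and applying $\sigma$, if necessary, we may thus assume
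\[
k=2,\qquad S=\{x_4=0\},\qquad n_3=v_3,\quad n_4=v_4 .
\]
Then $V\cap S$ consists of $\pm v_3$ and of a set $V_0$ of $2m$ points on the circle $\{x_3=x_4=0\}$.

Remove from $S$ small open discs about these points, in a $G$-invariant way. For large $j$, $M_j$ contains a normal graph over the remaining domain, and these graphs tend to $S$ in $C^2$. They are single valued because $M_j$ is embedded. They do not meet $S$, and after a reflection they lie in $\{x_4>0\}$. The images of such a graph under the reflections in $T_1,T_2,T_3$ and their products are disjoint or equal. Taking the lowest one, we obtain a graph $\Gamma_j$ invariant under these reflections.

The boundary circle of $\Gamma_j$ around $v_3$ meets $Q_j$ in an arc from $s_1$ to $s_2$. This arc cuts the corner $s_1\cap s_2$ off $Q_j$. The graph lies on the other side of the arc, since it reaches $s_3$. The images of the corner piece under $D_m$ therefore form a disc
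\[
\Delta_j\subset M_j\cap\{x_3>0,\ x_4>0\}
\]
which fills the hole of $\Gamma_j$ at $v_3$.

(iii) \emph{The contradiction.}
Fix $q\in S$ with $0<x_3(q)<1$, and let $\delta_j>0$ be the value of $x_4$ on $\Gamma_j$ above $q$. Use projective charts centered at the points of $V_0$, fix a small radius $\rho_2$, and let $\rho\ll\rho_2$. We take the discs removed about $V_0$ to have radius $\rho/2$.

By the Harnack inequality, $x_4\ge c\delta_j$ on $\Gamma_j$ over the circles $|\xi|=\rho_2$. Lemma~\ref{L:bar} then gives $x_4\ge c\delta_j\rho^\mu$ over the circles $|\xi|=\rho$, for large $j$ and with $c$ independent of $\rho$. Over these circles we also have $|x_3|\le\rho$.

Let $N_j$ be the union of $\Delta_j$ and of the part of $\Gamma_j\cap\{x_3>0\}$ that lies outside the discs $|\xi|<\rho$. On $N_j$ the function $x_4/x_3$ tends to $+\infty$ as $x_3\to0$. By Lemma~\ref{L:max} it has no interior minimum, so its minimum is attained over one of the circles $|\xi|=\rho$. Comparing with its value above $q$, we obtain
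\[
C\delta_j\ge c\,\delta_j\,\rho^{\mu-1}.
\]
Since $\mu<1$, this is false for small $\rho$.
\end{proof}

\begin{thm}\label{T:comp}
Let $F_j$ be smooth functions satisfying Assumption~\ref{A} with a common $\Lambda$, and let $M_j$ be corresponding solutions. Then a subsequence converges in $C^2$, with multiplicity one, to an admissible surface $M$ of class $C^{2,\alpha}$. If the $F_j$ converge smoothly, so does this subsequence.
\end{thm}

\begin{proof}
By Corollary~\ref{C:area} and Theorems~\ref{T:curv} and~\ref{T:dist}, area and curvature are uniformly bounded. A subsequence thus converges in $C^2$ to a $C^{2,\alpha}$-immersion $M$ into $S^3\setminus V$ of a closed connected surface of positive genus.

Such a surface cannot cover a great sphere. By Lemma~\ref{L:mirror} it is therefore transversal to all mirrors, and hence orthogonal to them. At a point $x\in T$ the normal of each sheet is consequently fixed by the stabilizer of $x$, and so it belongs to $\mathcal C$ by Theorem~\ref{T:cone}.

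Suppose that several sheets pass through $x$. They are mutually tangent, and as $\mathcal C$ is pointed they have the same normal. But $M_j$ is embedded and bounds a domain, so adjacent sheets of $M_j$ have almost opposite normals. Thus $M$ is embedded. For large $j$ the $M_j$ are invariant normal graphs over $M$, which shows that $M$ is admissible. The last assertion follows from the Schauder estimates.
\end{proof}

\section{A uniqueness result}\label{S:5}

In this section $F=H$. The fixed points of $\sigma$ in $T$ form the geodesic segment
\[
s_0=\{\arg z=\tfrac\pi{2m},\ \arg w=\tfrac\pi{2k}\}.
\]
Its images under the reflections in $T_1$ and $T_4$ form a quadrilateral $\Gamma$, which consists of four edges of the convex tetrahedron
\[
\Omega=\{|\arg z|\le\tfrac\pi{2m},\ |\arg w|\le\tfrac\pi{2k}\}.
\]
Lawson \cite{La} spans $\Gamma$ by a minimal disc in $\Omega$ and extends this disc by half-turns about the edges. The result is the closed embedded minimal surface $M_0=\xi_{m-1,k-1}$. The mirrors of $T_1$ and $T_4$ cut the disc into four congruent triangles, and $M_0\cap T$ consists of one of them together with its image under $\sigma$; see \cite{KW2}. So $M_0$ is admissible and $\sigma$-invariant.

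Kapouleas and Wiygul have characterized the Lawson surfaces by their symmetries and genus \cite{KW2}, and have determined the nullity of $\xi_{g,1}$ \cite{KW1}. We give short proofs of the two facts we need. The use of the rotation $R_\tau$ below is taken from their work.

\begin{thm}\label{T:uniq}
$M_0$ is the only admissible minimal surface invariant under $\sigma$.
\end{thm}

\begin{proof}
Let $M$ be such a surface. Since $\sigma$ exchanges the two sides of $Q$, we have $s_0\subset Q$. This segment cuts $Q$ into two triangles. Let $\Delta$ be the one with sides $s_0,s_1,s_4$. Reflecting $\Delta$ in $T_1$ and $T_4$ gives a minimal disc $D$ with boundary $\Gamma$. It lies in the hemisphere $\{\spd x{v_2+v_3}>0\}$, and hence in $\Omega$ by Lemma~\ref{L:max}. It suffices to show that any two minimal discs $D,D'\subset\Omega$ with boundary $\Gamma$ coincide.

Let $R_\tau$ rotate the plane of $(\operatorname{Re}z,\operatorname{Re}w)$ by the angle $\tau$. Its orbits are the fibres of the map $\varpi=(\operatorname{Im}z,\operatorname{Im}w)$. The set $\Omega$ is defined by
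\[
\operatorname{Re}z\ge|\operatorname{Im}z|\cot\tfrac\pi{2m},\qquad \operatorname{Re}w\ge|\operatorname{Im}w|\cot\tfrac\pi{2k},
\]
and $\Gamma$ by equality in both relations. So an orbit through a point of $\Gamma$ meets $\Omega$ only in that point, and $\varpi$ maps $\Gamma$ homeomorphically onto the boundary of the ellipse $\varpi(\Omega)$. In particular, every orbit that meets $\Omega$ meets both $D$ and $D'$.

We have $R_\pi D'\cap D=\emptyset$. Suppose that $R_\tau D'\cap D\ne\emptyset$ for some $0<\tau<\pi$, and take the largest such $\tau$. The intersection contains no boundary point of either disc, and it disappears when $\tau$ increases. By the strong maximum principle it is open and closed in $D$, which is impossible. The same holds for negative $\tau$. Thus $D$ and $D'$ meet each of these orbits in the same single point, and $D=D'$.
\end{proof}

\begin{lem}\label{L:nondeg}
The Jacobi operator $L=\Delta_{M_0}+|A|^2+2$ of $M_0$ has no nonzero $G$-invariant function in its kernel.
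\end{lem}

\begin{proof}
Killing fields provide three Jacobi fields. The first is the normal component $J_0$ of the generator of $R_\tau$. The disc $D$ meets each orbit at most once, so $J_0$ has one sign on $D$ and does not vanish identically. The other two come from the rotations of $z$ and of $w$:
\[
J_1=x_2\nu_1-x_1\nu_2,\qquad J_4=x_4\nu_3-x_3\nu_4 .
\]
They are nonnegative on $Q$ by Theorem~\ref{T:cone}, and not identically zero by Lemma~\ref{L:index}.

For $i\in\{0,1,4\}$ let $U_i\subset M_0$ be the open disc obtained by reflecting the triangle $\Delta$ repeatedly in its two sides other than $s_i$. Here reflection in $s_0$ means $\sigma$. Explicitly,
\[
U_0=\operatorname{int}D,\qquad U_1=M_0\cap\{x_1,x_2>0\},\qquad U_4=M_0\cap\{x_3,x_4>0\}.
\]
By symmetry and the strong maximum principle, $J_i$ has no zeros in $U_i$.

Now let $Lu=0$, where $u\ne0$ is $G$-invariant. We may assume that $u$ is even or odd under $\sigma$. We claim that some nodal domain $W$ of $u$ lies in one of the $U_i$. If $u$ is odd, it vanishes on $\Gamma$, and $U_0$ will do. If $u$ is even, it changes sign in $\Delta$, because $\int(|A|^2+2)u=0$. Two disjoint, connected, relatively open subsets of a triangle cannot both meet all three sides. So some component of $\Delta\cap\{u\ne0\}$ misses a side $s_i$, and the nodal domain containing it lies in $U_i$.

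The first Dirichlet eigenvalue of $L$ on $W$ is zero, and $J_i$ is a solution without zeros in $W$. For $\eta\in C_c^\infty(W)$ we have
\[
-\int_W\eta L\eta=\int_WJ_i^2\,|D(\eta/J_i)|^2 .
\]
Letting $\eta\to u$ in $H_0^1(W)$ shows that $u$ is a multiple of $J_i$ on $W$, and by analyticity on $M_0$. Hence $u=\spd{Kx}\nu$ for a skew-symmetric matrix $K$. Averaging over $G$, we may assume that $K$ commutes with $G$. Then every $n_i$ is a real eigenvector of $K$, so $K=0$. This contradicts $u\ne0$.
\end{proof}

\section{Existence of a solution}\label{S:6}

We use a degree modulo $2$ in the manner of Smale \cite{Sm} and White \cite{Wh}; see also \cite{RS}. We do not need to know whether $M_0$ is the only admissible minimal surface, since $\sigma$ arranges any others in pairs.

\begin{thm}\label{T:ex}
If $F$ is smooth and satisfies Assumption~\ref{A}, then \eqref{E:F} has a smooth admissible solution.
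\end{thm}

\begin{proof}
The functions $F_t=(1-t)H+tF$, $0\le t\le1$, satisfy Assumption~\ref{A} with the same $\Lambda$. By Theorem~\ref{T:comp} the set
\[
Z=\{\,(t,M): M\text{ smooth and admissible},\ F_t=0\text{ on }M\,\}
\]
is compact in the smooth topology. Let $Z_t$ denote its slices, and suppose that $Z_1=\emptyset$.

(i) \emph{The degree.} We consider the perturbed equations
\begin{equation}\label{E:pert}
F_t(\ka,x,\nu)=\varphi(x),\qquad\varphi\in E,
\end{equation}
where $E$ is a finite dimensional space of smooth $G$-invariant functions on $S^3$.

Near $(t,M)\in Z$ the admissible surfaces are the normal graphs of small invariant functions $u\in C^{2,\alpha}(M)$. In this chart \eqref{E:pert} is the zero set of a smooth map with values in the invariant functions of class $C^{0,\alpha}$. Its derivative in $u$ is an elliptic operator commuting with $G$. It can be joined to $\Delta_M-1$ through such operators, so it is Fredholm of index zero on the invariant functions.

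Since $M$ is embedded, every smooth invariant function on $M$ extends to one on $S^3$. As $Z$ is compact, we can choose $E$ so that the derivative in $(u,\varphi)$ is surjective at all points of $Z$. This remains true if $E$ is enlarged.

Fredholm maps are locally proper. Hence there are a neighbourhood $\mathcal U$ of $Z$ and a ball $B\subset E$ about $0$ with the following properties. The solutions $(t,M,\varphi)\in\mathcal U\times B$ of \eqref{E:pert} form a manifold $\mathcal W$ of dimension $1+\dim E$, with boundary $\mathcal W_0\cup\mathcal W_1$ at $t=0,1$, and the projection $\mathcal W\to B$ is proper. The charts of $\mathcal W$ are smoothly compatible by elliptic regularity. If $B$ is small, then $\mathcal W_1=\emptyset$. Thus the projection $\mathcal W_0\to B$ has degree zero modulo $2$.

(ii) \emph{The count at $t=0$.} Call $\varphi$ \emph{odd} if $\varphi\circ\sigma=-\varphi$. We claim that odd perturbations already make the derivative surjective at every $M\in Z_0$.

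For $M=M_0$ this follows from Lemma~\ref{L:nondeg}. If $M\ne M_0$, then $M\setminus\sigma M$ is a nonempty open subset of $M$ by Theorem~\ref{T:uniq}. Let $u$ be an invariant Jacobi field on $M$ orthogonal to all odd invariant functions. If $\psi$ is invariant and supported away from $\sigma M$, then $\psi-\psi\circ\sigma$ is odd and agrees with $\psi$ on $M$. So $u$ vanishes on $M\setminus\sigma M$, and by analyticity on $M$. Since the Jacobi operator is self-adjoint, the claim follows.

By compactness of $Z_0$, a finite dimensional space $E^-$ of odd functions suffices, and we may assume that $E^-\subset E$ from the start. By Sard's theorem there are arbitrarily small $\varphi\in E^-$ for which all solutions of
\begin{equation}\label{E:odd}
H=\varphi(x)
\end{equation}
near $Z_0$ are nondegenerate with respect to invariant variations. Such a $\varphi$ is a regular value of $\mathcal W_0\to B$.

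The map $\sigma$ reverses the normal, so it changes the sign of both sides of \eqref{E:odd}. It also preserves $Z_0$. It therefore permutes the finitely many solutions near $Z_0$. By Lemma~\ref{L:nondeg}, $M_0$ is isolated in $Z_0$, and exactly one solution lies near $M_0$. All others lie near the compact set $Z_0\setminus\{M_0\}$, on which $\sigma$ has no fixed point by Theorem~\ref{T:uniq}. For small $\varphi$ they thus occur in pairs. The total number is odd, contrary to (i).
\end{proof}

\section{Proof of Theorems \ref{T:A} and \ref{T:B}}\label{S:7}

\begin{proof}[Proof of Theorem~\ref{T:B}]
For smooth $F$ this is Theorem~\ref{T:ex}. In general, mollify $F$ in $\ka$ with a radial kernel, mollify in $y$, average over $G$, and subtract the value at $\ka=0$. This yields smooth functions $F_j$ which satisfy Assumption~\ref{A} with a common constant and converge to $F$ locally uniformly. By Theorem~\ref{T:comp}, a subsequence of the corresponding solutions converges in $C^2$ to an admissible surface of class $C^{2,\alpha}$. It solves \eqref{E:F}, and its genus is $(m-1)(k-1)$ by \eqref{E:chi}.
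\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:A}]
For $g=0$ take a great sphere. For $g=ab$ apply Theorem~\ref{T:ex} with $m=a+1$ and $k=b+1$. By Lemma~\ref{L:index}, the maximum of $d$ on the resulting surface is $b+1$ if $a\le b$. This number is invariant under congruence, so different factorizations give noncongruent solutions.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Br} S.~Brendle, \emph{Embedded Weingarten tori in $S^3$}, Adv. Math. \textbf{257} (2014).

\bibitem{CY} S.-Y.~Cheng and S.-T.~Yau, \emph{On the regularity of the solution of the $n$-dimensional Minkowski problem}, Comm. Pure Appl. Math. \textbf{29} (1976).

\bibitem{FGM} I.~Fern\'andez, J.~A.~G\'alvez and P.~Mira, \emph{Quasiconformal Gauss maps and the Bernstein problem for Weingarten multigraphs}, Amer. J. Math. \textbf{145} (2023).

\bibitem{GM} J.~A.~G\'alvez and P.~Mira, \emph{Uniqueness of immersed spheres in three-manifolds}, J. Differential Geom. \textbf{116} (2020).

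\bibitem{Ge} C.~Gerhardt, \emph{Minkowski type problems for convex hypersurfaces in the sphere}, Pure Appl. Math. Q. \textbf{3} (2007).

\bibitem{GT} D.~Gilbarg and N.~S.~Trudinger, \emph{Elliptic partial differential equations of second order}, 2nd ed., Springer, 1983.

\bibitem{GG} B.~Guan and P.~Guan, \emph{Convex hypersurfaces of prescribed curvatures}, Ann. of Math. \textbf{156} (2002).

\bibitem{GLW} Q.~Guang, Q.-R.~Li and X.-J.~Wang, \emph{The Minkowski problem in the sphere}, J. Differential Geom. \textbf{128} (2024).

\bibitem{HW} P.~Hartman and A.~Wintner, \emph{On the local behavior of solutions of non-parabolic partial differential equations}, Amer. J. Math. \textbf{75} (1953).

\bibitem{Ho} H.~Hopf, \emph{Differential geometry in the large}, Lecture Notes in Math. 1000, Springer, 1983.

\bibitem{KW1} N.~Kapouleas and D.~Wiygul, \emph{The index and nullity of the Lawson surfaces $\xi_{g,1}$}, Camb. J. Math. \textbf{8} (2020).

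\bibitem{KW2} N.~Kapouleas and D.~Wiygul, \emph{The Lawson surfaces are determined by their symmetries and topology}, J. Reine Angew. Math. \textbf{786} (2022).

\bibitem{KPS} H.~Karcher, U.~Pinkall and I.~Sterling, \emph{New minimal surfaces in $S^3$}, J. Differential Geom. \textbf{28} (1988).

\bibitem{La} H.~B.~Lawson, Jr., \emph{Complete minimal surfaces in $S^3$}, Ann. of Math. \textbf{92} (1970).

\bibitem{Ni} L.~Nirenberg, \emph{On nonlinear elliptic partial differential equations and H\"older continuity}, Comm. Pure Appl. Math. \textbf{6} (1953).

\bibitem{RS} H.~Rosenberg and G.~Smith, \emph{Degree theory of immersed hypersurfaces}, Mem. Amer. Math. Soc. \textbf{265} (2020).

\bibitem{ST} R.~Sa Earp and E.~Toubiana, \emph{Sur les surfaces de Weingarten sp\'eciales de type minimal}, Bol. Soc. Brasil. Mat. \textbf{26} (1995).

\bibitem{Si} L.~Simon, \emph{A H\"older estimate for quasiconformal maps between surfaces in Euclidean space}, Acta Math. \textbf{139} (1977).

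\bibitem{Sm} S.~Smale, \emph{An infinite dimensional version of Sard's theorem}, Amer. J. Math. \textbf{87} (1965).

\bibitem{Wh} B.~White, \emph{The space of minimal submanifolds for varying Riemannian metrics}, Indiana Univ. Math. J. \textbf{40} (1991).

\end{thebibliography}

\end{document}
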